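# Endpoint sparse domination for multipliers singular along a subspace, and the failure of the $L^1$ endpoint for the bilinear Hilbert transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Benea–Muscalu sparse domination theorem for $n$-linear multipliers of rank $k$ to the boundary of its range, including its vector-valued form. This determines the exact scalar sparse and weak-type ranges in rank one, and in every rank for exponents greater than $1$. We also show that the bilinear Hilbert transform satisfies no weak-type estimate with an $L^1$ input. In particular, it does not map $L^1\times L^2$ to $L^{2/3,\infty}$.

## 1. Results

### Setting

Let $d=n+1$, $1\le k<d/2$ and $\Gamma=\{\xi\in\mathbb R^d:\sum\xi_j=0\}$. Fix a $k$-dimensional subspace $\Gamma'\subset\Gamma$ which is a graph over every set of $k$ coordinates. Let $\mathfrak M$ be the class of symbols on $\Gamma$ with
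$$|\partial^\beta m(\xi)|\le\operatorname{dist}(\xi,\Gamma')^{-|\beta|},\qquad|\beta|\le\mathsf N,$$
where $\mathsf N\ge9d^2$ is fixed. Put
$$\Lambda_m(f_1,\dots,f_d)=\int_\Gamma m(\xi)\prod_j\hat f_j(\xi_j)\,d\xi=\int T_m(f_1,\dots,f_n)f_d .$$
Write $\langle f\rangle_{s,Q}=(|Q|^{-1}\int_Q|f|^s)^{1/s}$, omitting $s$ when $s=1$. Let $M$ be the Hardy–Littlewood maximal operator, and let
$$M_{\vec s}(\vec f)(x)=\sup_{Q\ni x}\prod_j\langle f_j\rangle_{s_j,Q}.$$
A family $\mathcal S$ of intervals is *sparse* if there are disjoint sets $E_Q\subset Q$ with $|E_Q|\ge|Q|/2$. It is standard (see Section 5) that
$$\|M_{\vec s}(\vec f)\|_q^q\approx\sup_{\mathcal S\text{ sparse}}\sum_{Q\in\mathcal S}|Q|\prod_j\langle f_j\rangle_{s_j,Q}^q,\qquad0<q<\infty.\tag{1.1}$$
We therefore say that *the $\vec s$-sparse bound holds* if $|\Lambda_m(\vec f)|\le C\|M_{\vec s}(\vec f)\|_1$ for all $m\in\mathfrak M$ and $f_j\in C_c^\infty$. Two conditions govern this bound:

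**(I)** $\displaystyle\sum_{j=1}^d\frac1{\min(s_j,2)}\le d-k$.

**(II)** At least $2k+1$ of the $s_j$ are greater than $1$.

### Previous results

Muscalu, Tao and Thiele [MTT] proved strong-type bounds for $T_m$ in an open range, extending Lacey and Thiele [LT].

The sparse bound is known when all $s_j>1$ and (I) is **strict**. This is due to Culiuc, Di Plinio and Ou [CDO] for $n=2$, and to Benea and Muscalu [BM, Theorem 1] in general. The latter theorem also has vector-valued and $L^q$ forms. For $n=2$, [CDO] shows that (I) is necessary and leaves the boundary undecided. Di Plinio and Fragkos [DF] estimate the growth of the constant near $(1,2,2)$.

The best boundary results I know are bilinear, scalar and unweighted.

* Di Plinio [DP] proved $T_m:L^{p_1}\times L^{p_2}\to L^{2/3,\infty}$ for $1/p_1+1/p_2=3/2$ and $1<p_1,p_2<2$, settling a conjecture recorded in [DT]. Hu [H] gave another proof for the bilinear Hilbert transform.
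* The corner $L^1\times L^2\to L^{2/3,\infty}$ is left open in [DP, Remark 2.4], even for the class $\mathfrak M$.
* Alves and Grafakos [AG] disproved restricted weak type $L^1\times L^1\to L^{1/2,\infty}$ for the bilinear Hilbert transform.

### New results

**Theorem A.** *Let $\vec s\in[1,\infty)^d$.*

*(a) If (I) and (II) hold, then the $\vec s$-sparse bound holds.*

*(b) Condition (I) is necessary.*

*(c) If $k=1$, condition (II) is also necessary.*

For example, the bilinear Hilbert transform has the sparse bounds $(\frac32,\frac32,\frac32)$ and $(\frac43,\frac43,2)$.

Call $\alpha\in[0,\frac12]^d$ *admissible* if $\sum\alpha_j=k$ and some $\alpha_j$ lies in $(0,\frac12)$. This is a closed polytope with only its vertices removed.

**Theorem B.** *Let $\alpha$ be admissible and $1/s_j=1-\alpha_j$. For $j\le n$ and $1\le l\le l_0$, let $s_j<r_j^l\le\infty$, and assume $1/r^l:=\sum_{j\le n}1/r_j^l>\alpha_d$. Let $X_j$ and $X$ be the iterated Lebesgue spaces with exponents $(r_j^l)_l$ and $(r^l)_l$ over a product of $\sigma$-finite spaces. Put $q_0=\min(1,r^1,\dots,r^{l_0})$. Let $0<q,t<\infty$ satisfy $1/t\le1/q-\alpha_d$, with strict inequality if $q>q_0$. Then*
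$$\big\|\,\|T_m(\vec f)\|_X\,v\big\|_q\lesssim\big\|M_{(s_1,\dots,s_n,t)}\big(\|f_1\|_{X_1},\dots,\|f_n\|_{X_n},v\big)\big\|_q\tag{1.2}$$
*for $m\in\mathfrak M$, $v\ge0$, and measurable $f_j(x,\omega)$ that are Schwartz in $x$. Moreover, if $s_j\le p_j\le\infty$ and $1/p=\sum_{j\le n}1/p_j>\alpha_d$, then*
$$\big\|\,\|T_m(\vec f)\|_X\big\|_{p,\infty}\lesssim\prod_{j\le n}\|f_j\|_{L^{p_j}(X_j)}.\tag{1.3}$$

By comparison, [BM, Theorem 1] requires $0<\alpha_j<\frac12$ for all $j$, together with the strict inequalities $1/s_j<1-\alpha_j$ and $1/t<1/q-\alpha_d$.

**Theorem C.** *Let $1\le p_j\le\infty$ and $1/p=\sum_{j\le n}1/p_j>0$. The estimate $\|T_m(\vec f)\|_{p,\infty}\lesssim\prod\|f_j\|_{p_j}$ holds uniformly on $\mathfrak M$ if $(p_1,\dots,p_n,2)$ satisfies (I) and (II). Condition (I) is necessary, and so is (II) when $k=1$.*

For $n=2$ this recovers the weak-type theorem of [DP] and [H]. For $n=3$, $k=1$ it gives, for instance, $L^1\times L^{4/3}\times L^{4/3}\to L^{2/5,\infty}$.

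The necessity of (II) comes from an explicit operator. Let $D=n-1$ and $a\in(\mathbb R\setminus\{0\})^D$, with $a_0:=1-\sum a_j\ne0$. Put $K(t)=t_1/|t|^{D+1}$ and
$$H(f_1,\dots,f_D,g)(x)=\mathrm{p.v.}\int_{\mathbb R^D}K(t)\prod_{j\le D}f_j(x-t_j)\,g(x-a\cdot t)\,dt .$$
For $D=1$ these are all the nondegenerate bilinear Hilbert transforms, up to sign.

**Theorem D.** *There is $c>0$ such that for every $\lambda>0$ there are $f_j,g\in C_c^\infty(-1,2)$ with $\|f_j\|_1=1$, $\|g\|_\infty\le1$ and*
$$|\{x\in(0,1):|H(f_1,\dots,f_D,g)(x)|>\lambda\}|\ge c.$$
*In particular, no nondegenerate bilinear Hilbert transform maps $L^1\times L^{p_2}$ to $L^{p,\infty}$, for any $p_2$ and $p$.*

One scalar case remains undecided here: $k\ge2$, with exactly $d-2k$ exponents equal to $1$ and all the others at least $2$.

The positive proof uses the localization principle of [BM] and the induction on the rank from [MTT]. Section 3 carries out that induction without a logarithmic loss. Section 4 passes to general functions without the loss of exponent incurred in [BM].

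## 2. Tiles and trees

Constants may depend on $\Gamma'$ and the exponents. In Sections 2–4 all functions are bounded, and $\mathbb R^d$ carries the maximum norm. For an interval $I$ with center $c_I$, put
$$\chi_I(x)=\Big(1+\frac{|x-c_I|}{|I|}\Big)^{-1},\qquad\mathsf A_If=\frac1{|I|}\int|f|\chi_I^{4d}.$$

Fix a large $C_0=C_0(d)$. A *multi-tile* is a pair $P=(I_P,\xi_P)$, with $I_P$ dyadic and $\xi_P\in|I_P|^{-1}\mathbb Z^d$, such that
$$|I_P|\Big|\sum_j\xi_{P,j}\Big|\le d,\qquad10d\le|I_P|\operatorname{dist}(\xi_P,\Gamma')\le C_0 .$$
A *wave packet* for $P_j=(I_P,\xi_{P,j})$ is a function $\phi$ with $|\phi|\le|I_P|^{-1}\chi_{I_P}^{8d}$ whose Fourier transform is supported within $|I_P|^{-1}$ of $\xi_{P,j}$. Let $F_j(P)$ be the supremum of $|\langle f_j,\phi\rangle|$ over these packets, and set
$$\Lambda_{\mathbb P}(\vec f)=\sum_{P\in\mathbb P}|I_P|\prod_jF_j(P),\qquad\operatorname{sh}\mathbb P=\bigcup_{P\in\mathbb P}I_P .$$

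Define the *offset* $o_j(P,\tau)=|I_P|(\xi_{P,j}-\tau)$. For $\zeta\in\Gamma'$, the offsets $o_j=o_j(P,\zeta_j)$ have two properties.

**(G1)** At least two of them satisfy $|o_j|\ge4$. Indeed, $\max|o_j|\ge10d$ and $|\sum o_j|\le d$.

**(G2)** If $b\ge1$ and $|o_j|\le b$ for $k$ indices, then $|o_j|\le C_1b$ for all $j$. To see this, apply the graph property to $\gamma-\zeta$, where $\gamma\in\Gamma'$ is nearest to $\xi_P$.

Put $B_1=4C_1$ and $B_2=C_1B_1$, and fix a power of two $R_0\ge10B_2$. A collection is *separated* if all ratios $|I_P|/|I_{P'}|$ are powers of $R_0$ and all vectors $|I_P|\xi_P$ are congruent modulo $R_0\mathbb Z^d$.

**Lemma 1.** *If $f_1,\dots,f_n$ are Schwartz and $f_d$ is bounded with compact support, then $|\Lambda_m(\vec f)|\lesssim\sup\Lambda_{\mathbb P}(\vec f)$, the supremum being over finite separated $\mathbb P$.*

*Proof.* This is the discretization of [MTT]. Decompose $m=\sum_{\ell\in2^{\mathbb Z}}m_\ell$ smoothly, with $20d\le\ell\operatorname{dist}(\xi,\Gamma')\le C_0-1$ on $\operatorname{supp}m_\ell$. Extend $m_\ell$ to $\mathbb R^d$ by orthogonal projection onto $\Gamma$. Localize it smoothly to cubes of radius $1/\ell$ centered in $\ell^{-1}\mathbb Z^d$. Only centers of multi-tiles contribute.

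Expand each piece in a Fourier series indexed by $u\in\mathbb Z^d$, times a product cutoff. The coefficients are $O((1+|u|)^{-\mathsf N})$. Each term gives a form $\int\prod_j(f_j*\varphi_j)$, and $|f_j*\varphi_j|\lesssim(1+|u|)^{8d}F_j(P)$ on $I_P$. Sum in $u$, and split the multi-tiles into $O(1)$ separated collections. ∎

From now on, all collections are finite and separated.

We need some freedom in the definition of a tree. A *$j$-system* on $\mathbb P$ is a family of subsets $\mathbb U(\tau)$, $\tau\in\mathbb R$, such that membership of $P$ depends only on $P_j$, and
$$\{P\in\mathbb P:|o_j(P,\tau)|\le4\}\subset\mathbb U(\tau)\subset\{P\in\mathbb P:|o_j(P,\tau)|\le B_2\}.$$
For dyadic $J$, the *tree* with top $(J,\tau)$ is $\{P\in\mathbb U(\tau):I_P\subset J\}$. A subset $\mathbb L$ of this tree is *lacunary* if its intervals are distinct and $|o_j(P,\tau)|\ge4$ on $\mathbb L$. The *size* of $\mathbb Q\subset\mathbb P$ is
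$$\sup\Big(\frac1{|J|}\sum_{P\in\mathbb L}|I_P|F_j(P)^2\Big)^{1/2},$$
taken over all tops and all lacunary $\mathbb L\subset\mathbb Q$. The *standard* system is $\mathbb U(\tau)=\{|o_j(P,\tau)|\le B_1\}$. Its size is denoted by $S_j$.

**Lemma 2.** *For any $j$-system, $\max_{\mathbb Q}F_j\le\operatorname{size}(\mathbb Q)\lesssim\max_{P\in\mathbb Q}\mathsf A_{I_P}f_j$.*

*Proof.* A singleton is lacunary for a top with offset $4$, which gives the first inequality.

For the second we use the classical size estimate, a consequence of John–Nirenberg and the weak $(1,1)$ bound for square functions [MS, Chapter 2]. If $\psi_I$, indexed by a family $\mathcal I$ of dyadic intervals, have mean zero and $|\psi_I|+|I||\psi_I'|\lesssim|I|^{-1}\chi_I^{8d}$, then
$$\sum_{I\in\mathcal I,\ I\subset J}|I||\langle f,\psi_I\rangle|^2\lesssim|J|\sup_{I\in\mathcal I}(\mathsf A_If)^2 .$$
Apply this to the packets of a lacunary set multiplied by $e^{-2\pi i\tau x}$. Their Fourier supports lie in $3\le|I||\xi|\le B_2+1$, which gives both the mean zero and the derivative bound. ∎

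The next lemma is the Lacey–Thiele selection argument, adapted to systems.

**Lemma 3.** *Fix a $j$-system on $\mathbb P$. Suppose $F_j(P)\le2\sigma$ and $\mathsf A_{I_P}(f_j^2)\le\mathsf e^2$ on $\mathbb P$. One can remove trees with $\sum|J|\lesssim\sigma^{-2}\mathsf e^2|\operatorname{sh}\mathbb P|$ so that the remainder has size at most $\sigma$.*

*Proof.* Treat the maximal intervals $I_P$ separately. We may then assume there is only one, $Q$, and use only tops with $J\subset Q$. Finitely many $\tau$ realize all triples of sets $\mathbb U(\tau)$, $\{o_j\ge4\}$, $\{o_j\le-4\}$, and we use only these $\tau$.

Consider the remaining lacunary sets with positive offsets and $\sum_{\mathbb L}|I_P|F_j(P)^2>\sigma^2|J|/2$. Choose one with largest $\tau$, remove its whole tree, and repeat. This produces $(\mathbb L_u,J_u,\tau_u)$ with $\tau_u$ nonincreasing. Then do the same with negative offsets and smallest $\tau$. The remainder has size at most $\sigma$. By symmetry it suffices to count the first family.

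The elements of $\bigcup\mathbb L_u$ have distinct $P_j$. They also satisfy
$$P\in\mathbb L_u,\quad P'\in\mathbb L_{u'},\quad|I_{P'}|<|I_P|,\quad|\xi_{P,j}-\xi_{P',j}|\le\frac2{|I_{P'}|}\quad\Longrightarrow\quad I_{P'}\cap J_u=\emptyset.\tag{2.1}$$
Indeed, $|o_j(P',\tau_u)|\le2+B_2/R_0<4\le o_j(P',\tau_{u'})$. Hence $\tau_{u'}<\tau_u$ and $u'>u$. So $P'\in\mathbb U(\tau_u)$ survived step $u$, which forces $I_{P'}\cap J_u=\emptyset$.

Let $E=\sum_u\sum_{\mathbb L_u}|I_P|F_j(P)^2$, so that $E\ge\frac12\sigma^2\sum|J_u|$. Choose packets with $\langle f_j,\phi_P\rangle\ge F_j(P)/2$. Put $\rho(x)=(1+(x-c_Q)^2/|Q|^2)^d$ and $\psi_P=\rho\phi_P$. Multiplying by a polynomial does not enlarge Fourier supports, and $|\psi_P|\lesssim|I_P|^{-1}\chi_{I_P}^{6d}$. We have
$$E\le2\|f_j/\rho\|_2\,\Big\|\sum|I_P|F_j(P)\psi_P\Big\|_2,\qquad\|f_j/\rho\|_2^2\lesssim\mathsf e^2|Q|.$$
It remains to show that the square of the norm of the sum is $O(E)$.

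Packets of equal scale interact only if their frequencies agree. They contribute $O(E)$ by Schur's test.

Fix $P\in\mathbb L_u$, and consider the selected $P'$ with $|I_{P'}|<|I_P|$ and $\langle\psi_P,\psi_{P'}\rangle\ne0$. By (2.1), their intervals avoid $J_u$. These intervals are also pairwise disjoint. For two of different lengths, (2.1) applies to that pair. For two equal intervals, separation forces equal $j$-th frequencies, so the multi-tiles coincide. Since $|I_P||I_{P'}||\langle\psi_P,\psi_{P'}\rangle|\lesssim\int_{I_{P'}}\chi_{I_P}^3$, unequal scales contribute at most
$$C\sigma^2\sum_u\sum_{I\subset J_u}\int_{\mathbb R\setminus J_u}\chi_I^3\lesssim\sigma^2\sum_u|J_u|\lesssim E.\qquad∎$$

## 3. A rank $k$ estimate without loss

Fix $\mathbb P$ and $\vec f$, and discard the multi-tiles on which some $F_j$ vanishes. Let
$$\mathsf d_j=C\max_{\mathbb P}\mathsf A_{I_P}f_j,\qquad\mathsf e_j=C\max_{\mathbb P}\mathsf A_{I_P}(f_j^2)^{1/2},\qquad\sigma_j(N)=\min(\mathsf d_j,\mathsf e_jN^{-1/2}).$$
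Here $N$ ranges over $1,4,16,\dots$. By Lemma 2, we can choose $C$ so that all sizes in index $j$ are at most $\sigma_j(1)$. Note that
$$\sum_{N'\le N}N'\sigma_j(N')\le2N\sigma_j(N).\tag{3.1}$$

Suppose that $j$-systems on $\mathbb Q\subset\mathbb P$ are given for some indices $j$, with sizes at most $\sigma_j(N_0)$. Apply Lemma 3 in each of these indices with $\sigma=\mathsf e_j(4N)^{-1/2}$, successively for $N=N_0,4N_0,\dots$. We obtain the following decomposition.

**(D)** $\mathbb Q=\bigsqcup_{N\ge N_0}\mathbb Q_N$, where $\mathbb Q_N$ has sizes at most $\sigma_j(N)$. Each $\mathbb Q_N$ is a disjoint union of pieces contained in trees with $\sum|J|\lesssim N|\operatorname{sh}\mathbb Q|$.

**Proposition 4.** $\displaystyle\Lambda_{\mathbb P}(\vec f)\lesssim|\operatorname{sh}\mathbb P|\sum_{N\ge1}N^k\prod_{j=1}^d\sigma_j(N)$.

*Proof.* Call a set $A$ of indices *frozen* on $\mathbb Q$ if for each $i\in A$ there is $\tau_i$ such that one of the following holds throughout $\mathbb Q$:

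* $|o_i(P,\tau_i)|\le4$, in which case $i$ is *narrow*;
* $4<|o_i(P,\tau_i)|\le B_1$, in which case $i$ is *wide*.

We prove the following by induction on $r=1,\dots,k$. If $A$ is frozen on $\mathbb Q$, $|A|=k-r$, and $S_j(\mathbb Q)\le\sigma_j(N_0)$ for $j\notin A$, then
$$\Lambda_{\mathbb Q}\lesssim|\operatorname{sh}\mathbb Q|\prod_{i\in A}S_i(\mathbb Q)\sum_{N\ge N_0}N^r\prod_{j\notin A}\sigma_j(N).\tag{3.2}$$
The proposition is the case $r=k$, $N_0=1$.

*The case $r=1$.* The set $\{\zeta\in\Gamma':\zeta_i=\tau_i\text{ for }i\in A\}$ is a line, parametrized by $\zeta_j$ for each $j\notin A$. Let $B=B_1$ if all frozen indices are narrow, and $B=B_2$ otherwise. For $\zeta$ on this line put
$$\mathbb V(\zeta)=\{P\in\mathbb Q:|I_P||\xi_P-\zeta|\le B\}.$$
By separation, the elements of $\mathbb V(\zeta)$ have distinct intervals. By (G2), for $j\notin A$ the set $\mathbb V(\zeta)$ contains every $P\in\mathbb Q$ with $|o_j(P,\zeta_j)|\le4$. It follows that $P\mapsto P_j$ is injective on $\mathbb Q$, and that $\mathbb U(\zeta_j)=\mathbb V(\zeta)$ is a $j$-system. Apply (D) to these systems, starting from $N=1$.

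Consider a piece of $\mathbb Q_N$ lying in $\mathbb V(\zeta)$, with top interval $J$. By (G1), split it into $O(1)$ parts, on each of which two fixed indices have offsets at least $4$ in modulus. If there is a wide frozen index, take it as one of the two. Use Cauchy–Schwarz in these two indices and the supremum in the others. After extracting the factor $|J|$, the indices contribute as follows.

* An index $i\in A$ contributes at most $S_i(\mathbb Q)$, in either role.
* A supremum in $j\notin A$ contributes at most $\sigma_j(\max(N,N_0))$.
* A square sum in $j\notin A$ contributes at most $\sigma_j(N)$. If all frozen indices are narrow, it is also at most $S_j(\mathbb Q)\le\sigma_j(N_0)$.

If some frozen index is wide, at most one square sum has its index outside $A$. In both cases, therefore,
$$\Lambda_{\mathbb Q_N}\lesssim|\operatorname{sh}\mathbb Q|\prod_{i\in A}S_i(\mathbb Q)\sum_{l\notin A}N\sigma_l(N)\prod_{j\notin A\cup\{l\}}\sigma_j(\max(N,N_0)).$$
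Summing in $N$, with (3.1) for $N<N_0$, gives (3.2).

*The case $r>1$.* Apply (D) to the standard systems for $j\notin A$, starting from $N_0$. Each piece of $\mathbb Q_{N'}$ lies in a tree for some index $l\notin A$. It splits into two parts on which $A\cup\{l\}$ is frozen. The induction hypothesis, with $N'$ in place of $N_0$, gives
$$\Lambda_{\mathbb Q}\lesssim|\operatorname{sh}\mathbb Q|\prod_{i\in A}S_i(\mathbb Q)\sum_{l\notin A}\ \sum_{N_0\le N'\le N}N'\sigma_l(N')\,N^{r-1}\prod_{j\notin A\cup\{l\}}\sigma_j(N).$$
Sum in $N'$ using (3.1). ∎

## 4. The endpoint sparse bound

Fix an admissible $\alpha$, and let $1/s_j=1-\alpha_j$ and $\mathcal J=\{j:0<\alpha_j<\frac12\}$. Since $2\sum_{\mathcal J}\alpha_j$ is a positive integer, $|\mathcal J|\ge2$. Hence
$$\varrho:=\sum_{j\in\mathcal J}(1-\alpha_j)>1.\tag{4.1}$$

For dyadic $I\subset Q$ we have $\mathsf A_Iu\lesssim\inf_IM(u1_{3Q})+\mathsf A_Qu$. The maximal theorem then gives
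$$\Big|\bigcup\{I\subset Q:\mathsf A_Iu>\lambda\}\Big|\lesssim\lambda^{-1}|Q|\,\mathsf A_Qu,\tag{4.2}$$
the case $\lambda\lesssim\mathsf A_Qu$ being trivial.

**Proposition 5.** *Suppose all $I_P$, $P\in\mathbb P$, lie in a dyadic interval $Q$. Suppose $\mathsf A_I|f_j|^{s_j}\le1$ for all $j$, both for $I=Q$ and for each $I=I_P$. Then $\Lambda_{\mathbb P}(\vec f)\lesssim|Q|$.*

*Proof.* First let $g_j=f_j$ for $j\notin\mathcal J$. For $j\in\mathcal J$, let $|g_j|\le1$ and $\mathsf A_{I_P}g_j\le\delta_j$ on a subcollection $\mathbb Q$. Let $\beta_j\in(0,\frac12)$ satisfy $\sum_{\mathcal J}\beta_j=\sum_{\mathcal J}\alpha_j$.

For these data, $\sigma_j(N)\lesssim N^{-\alpha_j}$ when $j\notin\mathcal J$. When $j\in\mathcal J$,
$$\sigma_j(N)\lesssim\min\big(\delta_j,(\delta_j/N)^{1/2}\big)=\delta_j^{1-\beta_j}N^{-\beta_j}\min\big((N\delta_j)^{\beta_j},(N\delta_j)^{\beta_j-1/2}\big).$$
The last minimum is at most $1$, and its sum over $N$ is $O(1)$. The remaining powers of $N$ multiply to $N^{-k}$. Proposition 4 gives
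$$\Lambda_{\mathbb Q}(\vec g)\lesssim|\operatorname{sh}\mathbb Q|\prod_{j\in\mathcal J}\delta_j^{1-\beta_j}.\tag{4.3}$$

Now, for $j\in\mathcal J$ and $\nu\in\mathbb Z$, put
$$f_{j,\nu}=f_j1_{\{2^{\nu-1}<|f_j|^{s_j}\le2^\nu\}},\qquad u_{j,\nu}=|f_{j,\nu}|^{s_j}.$$
Fix $\vec\nu\in\mathbb Z^{\mathcal J}$, and let $\vec f_{\vec\nu}$ be the tuple with $f_j$ replaced by $f_{j,\nu_j}$ for $j\in\mathcal J$. For $i\ge0$, let $\mathbb P_i$ consist of those $P$ with
$$2^{-i-1}<\max_{j\in\mathcal J}\mathsf A_{I_P}u_{j,\nu_j}\le2^{-i}.$$
These sets cover all multi-tiles that contribute. By (4.2),
$$|\operatorname{sh}\mathbb P_i|\lesssim2^i|Q|\sum_{j\in\mathcal J}\mathsf A_Qu_{j,\nu_j}.$$
Apply (4.3) with $g_j=2^{-\nu_j/s_j}f_{j,\nu_j}$ and $\delta_j=2^{1-\nu_j-i}$. This gives
$$\Lambda_{\mathbb P_i}(\vec f_{\vec\nu})\lesssim2^{-i(\varrho-1)}\,2^{\sum_{\mathcal J}\nu_j(\beta_j-\alpha_j)}\,|Q|\sum_{j\in\mathcal J}\mathsf A_Qu_{j,\nu_j}.$$

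As in multilinear real interpolation (compare [DP, Section 2]), we let $\beta$ depend on $\vec\nu$. Fix a small $\varepsilon>0$. Starting from $\alpha$, subtract $\varepsilon$ at an index where $\nu_j$ is largest, and add $\varepsilon$ at another index where it is smallest. The middle factor becomes $2^{-\varepsilon(\max\nu_j-\min\nu_j)}$. With any one coordinate of $\vec\nu$ fixed, its sum over the others is $O(1)$. The sum in $i$ converges by (4.1). By sublinearity,
$$\Lambda_{\mathbb P}(\vec f)\lesssim|Q|\sum_{j\in\mathcal J}\sum_\nu\mathsf A_Qu_{j,\nu}=|Q|\sum_{j\in\mathcal J}\mathsf A_Q|f_j|^{s_j}\lesssim|Q|.\qquad∎$$

**Proof of Theorem A(a).** We use the stopping time of [BM]. Start from the maximal intervals $I_P$ of a collection $\mathbb P$. The children of $Q$ are the maximal dyadic $I\subset Q$ with $\mathsf A_I|f_j|^{s_j}>C\mathsf A_Q|f_j|^{s_j}$ for some $j$. For large $C$, (4.2) shows that the resulting family $\mathcal S$ is sparse.

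Assign each $P$ to the smallest $Q\in\mathcal S$ containing $I_P$. Proposition 5 and homogeneity give
$$\Lambda_{\mathbb P}(\vec f)\lesssim\sum_{Q\in\mathcal S}|Q|\prod_j(\mathsf A_Q|f_j|^{s_j})^{1/s_j}.$$
Since $1\le s_j\le2$,
$$(\mathsf A_Q|f_j|^{s_j})^{1/s_j}\lesssim\sum_{l_j\ge0}2^{-(2d-1)l_j}\langle f_j\rangle_{s_j,2^{l_j}Q}.$$
Also $\prod_j\langle f_j\rangle_{s_j,2^{l_j}Q}\le2^{d\max l_j}\inf_QM_{\vec s}(\vec f)$. Summing, and using sparseness, we get $\Lambda_{\mathbb P}(\vec f)\lesssim\|M_{\vec s}(\vec f)\|_1$. Lemma 1 and monotone convergence yield
$$\int|T_m(f_1,\dots,f_n)|\,v\lesssim\|M_{\vec s}(f_1,\dots,f_n,v)\|_1\qquad(v\ge0).\tag{4.4}$$

Finally, let $\vec s$ be any tuple satisfying (I) and (II). Set
$$\bar\alpha_j=1-\frac1{\min(s_j,2)},\qquad\alpha_j=\frac{k\,\bar\alpha_j}{\sum_i\bar\alpha_i}.\tag{4.5}$$
By (I), $\alpha_j\le\bar\alpha_j$. By (II), more than $2k$ of the $\alpha_j$ are positive, so $\alpha$ is admissible. The result follows from (4.4), because averages increase with the exponent. ∎

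## 5. Vector-valued and weak-type bounds

Fix three dyadic grids such that every interval lies in a grid interval of comparable length. By monotone convergence, it suffices to estimate suprema over a finite family $\mathcal F$ in one grid.

Given at most $d$ locally integrable functions $u_j\ge0$, start from the maximal intervals of $\mathcal F$. Let the children of $S$ be the maximal dyadic $J\subset S$ with $\langle u_j\rangle_J>2d\langle u_j\rangle_S$ for some $j$. This produces a sparse family $\mathcal S$. Let $\mathcal F_S$ consist of the members of $\mathcal F$ contained in $S$ but in no child of $S$. The following are all at most $4d\langle u_j\rangle_S$:

* the averages of $u_j$ on members of $\mathcal F_S$;
* the averages of $u_j$ on the children of $S$;
* the values of $u_j$, almost everywhere on $S$ outside the children.

Taking $u_j=|f_j|^{s_j}$ proves the nontrivial half of (1.1).

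Fix $\alpha$ and $s_j$ as in Theorem B, and put $1/t_q=1/q-\alpha_d$ for $q\le1$. Say that nonnegative functions $(G;f_1,\dots,f_n)$ satisfy $\mathcal D(q,t)$ if
$$\|Gv\|_q\lesssim\|M_{(s_1,\dots,s_n,t)}(\vec f,v)\|_q\qquad\text{for all }v\ge0.$$
By (4.4), $(|T_m\vec f|;|f_1|,\dots,|f_n|)$ satisfies $\mathcal D(1,t_1)$. Below we may assume that $v$ is bounded with compact support, that none of $f_1,\dots,f_n,v$ vanishes almost everywhere, and that the right side is finite.

**Step 1: $\mathcal D(1,t_1)$ implies $\mathcal D(q,t_q)$ for $q<1$.** Put $w=v^{t_q}$, $\kappa=q/t_q=1-q\alpha_d$ and $\pi_Q=\prod_{j\le n}\langle f_j\rangle_{s_j,Q}$. Let $Z$ be the $q$-th power of the right side of $\mathcal D(q,t_q)$. Define
$$\Phi(x)=\sup_{Q\ni x}\pi_Q^q\langle w\rangle_Q^{\kappa-1},\qquad h=w^{1-\alpha_d}\Phi^{1-1/q},$$
where $Q$ ranges over intervals of the three grids with $w(Q)>0$.

We first show that $\int w\Phi\lesssim Z$. Stop with respect to the $f_j^{s_j}$, and put $\Psi_S(x)=\sup_{x\in Q\subset S}|Q|/w(Q)$, over dyadic $Q$. Considering maximal intervals gives $w(\{\Psi_S>\lambda\})\le|S|/\lambda$. Since $0\le1-\kappa<1$, Kolmogorov's inequality bounds the contribution of $\mathcal F_S$ by
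$$C\pi_S^q\int_Sw\,\Psi_S^{1-\kappa}\lesssim\pi_S^q\,w(S)^\kappa|S|^{1-\kappa}=|S|\,\big(\pi_S\langle v\rangle_{t_q,S}\big)^q.$$
These terms sum to $O(Z)$ by sparseness.

Next, on each grid interval $Q$ we have $\Phi\ge\pi_Q^q\langle w\rangle_Q^{\kappa-1}$. Hence
$$\pi_Q\langle h\rangle_{s_d,Q}\le\pi_Q^q\langle w\rangle_Q^\kappa.$$
Since $t_1=s_d$, the hypothesis gives $\int Gh\lesssim Z$. Finally $(Gv)^q=(Gh)^q(w\Phi)^{1-q}$, so Hölder's inequality gives $\int(Gv)^q\lesssim Z$.

**Step 2: adding one Lebesgue norm.** This is a form of the transfer principle of [CDO2] and [LN]. Suppose $(G(\cdot,\omega);f_j(\cdot,\omega))$ satisfies $\mathcal D(q,t_q)$ uniformly in $\omega\in W$. Let $s_j<r_j\le\infty$ and $\alpha_d<1/r=\sum_{j\le n}1/r_j\le1/q$. We claim that $(\|G\|_{L^r(W)};\|f_j\|_{L^{r_j}(W)})$ satisfies $\mathcal D(q,t_q)$.

Put $1/r_d=1/q-1/r$ and $\vec\tau=(s_1,\dots,s_n,t_q)$. Then $r_j>\tau_j$ for all $j\le d$, and $\sum_{j\le d}q/r_j=1$. By the converse of Hölder's inequality, it suffices to bound $\iint(Gf_d)^q$ for $f_d\ge0$ with $\|f_d(x,\cdot)\|_{r_d}\le v(x)$. By hypothesis,
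$$\iint(Gf_d)^q\lesssim\iint M_{\vec\tau}(f_1,\dots,f_d)^q .$$

Stop with respect to $u_j=\|f_j\|_{L^{r_j}(W)}^{\tau_j}$. On $S\times W$, define $g_j$ by replacing $f_j^{\tau_j}$ on each child by its average in $x$. This preserves averages on members of $\mathcal F_S$. Minkowski's inequality gives $\|g_j(x,\cdot)\|_{r_j/\tau_j}\lesssim\langle u_j\rangle_S$. By Hölder's inequality and the maximal theorem in $x$, the family $\mathcal F_S$ contributes at most
$$\iint_{S\times W}\prod_j(Mg_j)^{q/\tau_j}\lesssim\prod_j\|g_j\|_{L^{r_j/\tau_j}(S\times W)}^{q/\tau_j}\lesssim|S|\prod_j\langle u_j\rangle_S^{q/\tau_j}.$$
Summing over $\mathcal S$ proves the claim.

Apply Step 1, and then Step 2 repeatedly from the innermost variable outward. This proves (1.2) for $q\le q_0$.

**Step 3: $q>q_0$.** Put $1/\rho=1/q_0-1/q$ and $1/\tau=1/t_{q_0}-1/t$. The strict hypothesis on $t$ says that $\tau<\rho$. By Hölder's inequality and the maximal theorem,
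$$\|Gv\|_q=\sup_{\|u\|_\rho=1}\|Gvu\|_{q_0}\lesssim\sup_{\|u\|_\rho=1}\|M_{(s_1,\dots,s_n,t)}(\vec f,v)\,M_\tau u\|_{q_0}\lesssim\|M_{(s_1,\dots,s_n,t)}(\vec f,v)\|_q .$$

**Step 4: weak type.** Assume $\mathcal D(q,t_q)$ and $\|f_j\|_{p_j}=1$. Then $U=\prod_{j\le n}M_{s_j}f_j$ has $\|U\|_{p,\infty}\lesssim1$. Given $0<|E|<\infty$, put $\lambda=C|E|^{-1/p}$ and $E'=E\cap\{U\le\lambda\}$. For large $C$ we have $|E'|\ge|E|/2$.

Every $Q$ meeting $E'$ has $\pi_Q\le\lambda$. So the maximal function in $\mathcal D(q,t_q)$, with $v=1_{E'}$, is at most $\min(U,\lambda)(M1_E)^{1/t_q}$. By rearrangement,
$$\int_{E'}G^q\lesssim\int_0^\infty\max(y,|E|)^{-q/p}\min(1,|E|/y)^{q/t_q}\,dy\lesssim|E|^{1-q/p}.$$
The integral converges because $1/p>\alpha_d$. Taking $E$ inside a level set of $G$ gives $\|G\|_{p,\infty}\lesssim1$. This completes the proof of Theorem B. ∎

**Sufficiency in Theorem C.** If $p<2$, take the $\alpha$ that (4.5) associates with $(p_1,\dots,p_n,2)$. Then $\alpha_d\le\frac12<1/p$. If $p\ge2$, all $p_j\ge2$, and we take the $\alpha$ associated with $(2,\dots,2,s)$ for $s>1$ close to $1$. In both cases Step 4 applies with $q=1$. ∎

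## 6. Necessity of (I)

We adapt the single-scale example of [L] and [CDO]. Define $\bar\alpha_j$ as in (4.5). Fix a smooth $\varphi\ge0$ supported in $[-\frac14,\frac14]$ with $\varphi(0)>0$. For large $N$ put
$$f_j(x+j)=\begin{cases}N\varphi(Nx),&s_j<2,\\N^{1/2}\varphi(x)e^{2\pi iNx^2},&s_j\ge2.\end{cases}$$
Then $\|f_j\|_{s_j}\lesssim N^{\bar\alpha_j}$. By scaling or stationary phase, $|\hat f_j|\lesssim1$ everywhere and $|\hat f_j|\gtrsim1$ on $[-cN,cN]$. Bernstein's inequality gives $|\hat f_j'|\lesssim1$.

Let $\Xi$ be the set of $\gamma\in\Gamma'$ with $|\gamma|\le cN$ whose last $k$ coordinates are integers. Then $\#\Xi\approx N^k$. Fix a nonzero bump $\phi\ge0$ on $\Gamma$, supported away from $\Gamma'$ in a sufficiently small neighborhood of $0$. The symbols
$$m=\sum_{\gamma\in\Xi}\epsilon_\gamma\phi(\cdot-\gamma),\qquad|\epsilon_\gamma|=1,$$
lie in a fixed multiple of $\mathfrak M$. Each $\hat f_j$ is nearly constant on each bump, so suitable phases give $\Lambda_m(\vec f)\gtrsim N^k$.

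If (I) fails, then $\sum\bar\alpha_j<k$. At least two $s_j$ are then below $2$, so $\sum1/s_j>1$. The supports of the $f_j$ are separated, and therefore
$$M_{\vec s}(\vec f)(x)\lesssim N^{\sum\bar\alpha_j}(1+|x|)^{-\sum1/s_j}.$$
Letting $N\to\infty$ proves Theorem A(b).

For Theorem C, use the same functions with $s_j=p_j$ for $j\le n$. The bump at $\gamma$ contributes $e^{-2\pi i\gamma_dx}U_\gamma(x)$ to $T_m\vec f$, and its phase can be chosen so that $\operatorname{Re}U_\gamma\gtrsim1$ on $[0,1]$. Multiply these phases by independent random signs indexed by the $O(N)$ values of $\gamma_d$. By Cauchy–Schwarz, the resulting square function is $\gtrsim N^{k-1/2}$.

By the Khinchine and Paley–Zygmund inequalities, some choice of signs gives $|T_m\vec f|\gtrsim N^{k-1/2}$ on a set of measure $\gtrsim1$. A weak-type bound thus forces $\sum_{j\le n}\bar\alpha_j\ge k-\frac12$. This is (I) for $(p_1,\dots,p_n,2)$. ∎

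## 7. Proof of Theorem D

As in Kolmogorov's example for Fourier series, we use point masses at carefully chosen positions. We construct $g$ so that tiny displacements of the masses insert independent signs at $h$ different scales. This forces an output of size $\sqrt h$.

Fix $0<\theta<1/(10(1+|a_0|))$. Then fix $\eta\in2^{-\mathbb N}$ with
$$\eta\Big(1+\sum_{j=1}^D|a_j|\Big)\le\tfrac12\theta\min(1,|a_0|).\tag{7.1}$$
Let $h$ be a large integer, and let $R$ be a power of two that is sufficiently large depending on $h$. Constants are independent of $R$, and also of $h$ unless indicated.

### A tree of intervals

The root is $[0,1)$, of generation $0$ and label $0$. A node $I$ of generation $i<h$ and label $u(I)$ is subdivided as follows. Put
$$u^+(I)=u(I)+2^{h-1-i},\qquad\ell_I=R^{-u^+(I)}.$$

* The *big child* is $I^\circ=[c_I,c_I+\eta|I|)$. It has label $u(I)$.
* The *small children* are the dyadic intervals of length $\ell_I$ that partition $I\setminus I^\circ$. They have label $u^+(I)$.

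Nodes of generation $h$ are *leaves*. A node of label $u$ has length between $\eta^hR^{-u}$ and $R^{-u}$, so the construction makes sense for large $R$.

The binary digits of a label record the sequence of big and small steps leading to the node. In particular, all descendants of $I^\circ$ have label less than $u^+(I)$. Hence
$$\ell_I\le\eta^{-h}R^{-1}|J|\qquad\text{for every leaf }J\subset I^\circ.\tag{7.2}$$

### The function $g$

Let $\Sigma(z)$ be the set of labels of the small nodes containing $z$. Define
$$g(z)=1_{[0,1)}(z)\prod_{u\in\Sigma(z)}(-1)^{\lfloor R^uz\rfloor}.$$
Both $\Sigma$ and $g$ are constant on leaves. The small children of a node are subdivided identically, and $R$ is even. Therefore, if $\nu\in\mathbb Z$ and $z,z+\nu\ell_I\in I\setminus I^\circ$, then
$$\Sigma(z+\nu\ell_I)=\Sigma(z),\qquad g(z+\nu\ell_I)=(-1)^\nu g(z).\tag{7.3}$$

Let $\Omega$ be the set of $z\in[-1,2]$ lying within $2DR^{-u}$ of the lattice $\eta^hR^{1-u}\mathbb Z$ for some $1\le u<2^h$. Then $|\Omega|\lesssim_hR^{-1}$.

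**Lemma 6.** *If $z\notin\Omega$ and $\nu_u\in\{0,\dots,D\}$ for $1\le u<2^h$, then*
$$g\Big(z+\sum_u\nu_uR^{-u}\Big)=g(z)\prod_{u\in\Sigma(z)}(-1)^{\nu_u}.$$

*Proof.* Both sides vanish if $z\notin[-1,2]$. Otherwise, perform the shifts in decreasing order of $u$. At step $u$, the old and new points are within $2DR^{-u}$ of $z$. They therefore lie in the same dyadic interval of length $\eta^hR^{1-u}$, and hence in the same nodes of label less than $u$.

If there is no such node, or the smallest one is a leaf, then nothing changes and $u\notin\Sigma$. Otherwise, let $I$ be the smallest one. Both points lie in $I\setminus I^\circ$, and $u^+(I)\ge u$, with equality exactly when $u\in\Sigma$. Apply (7.3) with $\nu=\nu_uR^{u^+(I)-u}$. In every case $\Sigma$ is preserved. ∎

### The point masses

Fix $\varepsilon_0\in2^{\mathbb Z}$ with $\varepsilon_0\le\min_{1\le j\le D}|a_j|$. For each leaf $J$ and each $j\le D$, choose $y_{J,j}\in J$ with $a_jy_{J,j}\in\varepsilon_0|J|\mathbb Z$. All lengths are powers of two, so (7.2) gives
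$$a_jy_{J,j}\in2\ell_I\mathbb Z\qquad\text{whenever }J\subset I^\circ.\tag{7.4}$$
Define the probability measures $\mu_j=\sum_J|J|\delta_{y_{J,j}}$ and $\mu=\mu_1\otimes\dots\otimes\mu_D$.

Take independent random signs $\epsilon_{I,j}$, indexed by the non-leaf nodes and $j\le D$. Move each mass to
$$y^\epsilon_{J,j}=y_{J,j}+a_j^{-1}\sum_{I:\ J\subset I^\circ,\ \epsilon_{I,j}=-1}\ell_I .$$
By (7.2), the displacement is $O_h(|J|/R)$. For fixed $J$, the lengths $\ell_I$ in this sum are distinct.

For an atom $y$ of $\mu$, write $y^\epsilon$ for the displaced point. Put $\mathbf x=(x,\dots,x)$ and $z=a_0x+a\cdot y$. Away from the displaced masses, $H$ applied to the displaced measures and $g$ equals
$$H^\epsilon(x)=\int K(\mathbf x-y^\epsilon)\,g(a_0x+a\cdot y^\epsilon)\,d\mu(y).$$
We compare it with
$$\Pi^\epsilon(x)=\int K(\mathbf x-y)\,g(z)\prod_{j\le D}\ \prod_{I:\ y_j\in I^\circ,\ u^+(I)\in\Sigma(z)}\epsilon_{I,j}\ d\mu(y).\tag{7.5}$$

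### The error is small

Choose $C_2$, independent of $h$ and $R$, so that
$$Y=\{x\in[0,1):M\mu_j(x)\le C_2\text{ for all }j\}$$
has measure at least $1-\theta/4$. On $Y$ we have $|x-y_{J,j}|\ge|J|/C_2$, and so $|y^\epsilon-y|\lesssim_hR^{-1}|\mathbf x-y|$. The smoothness of $K$ and Lemma 6 give
$$|H^\epsilon(x)-\Pi^\epsilon(x)|\lesssim_h\int\frac{R^{-1}+1_\Omega(z)}{|\mathbf x-y|^D}\,d\mu(y),\qquad x\in Y.$$

Integrate over $Y$, and split into the $O_h(\log R)$ dyadic ranges $|\mathbf x-y|\approx\rho$. In each range, the term $R^{-1}$ contributes $O(R^{-1})$ by the definition of $Y$.

For the other term, change variables from $x$ to $z$ with $y$ fixed; this uses $a_0\ne0$. For fixed $z$, all contributing $y$ lie within $O(\rho)$ of $(z,\dots,z)$. If there are any, then $z$ is within $O(\rho)$ of $Y$, so their total mass is $O(\rho^D)$. This term thus contributes $O(|\Omega|)$. Consequently, for every $\epsilon$,
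$$\int_Y|H^\epsilon-\Pi^\epsilon|\lesssim_h\frac{\log R}R.\tag{7.6}$$

### The main term is large

For each $j$, the inner product in (7.5) has at most one factor. Indeed, its conditions say that the big/small sequences of $y_j$ and $z$ first differ at the generation of $I$. So $\Pi^\epsilon(x)$ is a real polynomial of degree at most $D$ in the signs. The coefficient of $\epsilon_{I,1}\cdots\epsilon_{I,D}$ is
$$b_I(x)=\int_{(I^\circ)^D}K(\mathbf x-y)\,g(z)\,1_{\{u^+(I)\in\Sigma(z)\}}\,d\mu(y).$$

Let $x\in X_I:=c_I+|I|[\theta,2\theta]$ and $y\in(I^\circ)^D$. We have
$$z-c_I=a_0(x-c_I)+\sum_ja_j(y_j-c_I).$$
By (7.1), $\eta|I|<|z-c_I|<|I|/2$. Thus $z\in I\setminus I^\circ$, and the indicator equals $1$. By (7.3) and (7.4), $g(z)$ takes the same value $\pm1$ for all atoms $y\in(I^\circ)^D$.

Also $x-y_j\in[\theta|I|/2,2\theta|I|]$, so $K(\mathbf x-y)\gtrsim|I|^{-D}$. Since $\mu((I^\circ)^D)=(\eta|I|)^D$, we conclude that $|b_I|\gtrsim1$ on $X_I$.

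The function $\mathsf n=\sum_I1_{X_I}$, summed over non-leaf nodes, satisfies $\mathsf n\le h$ and $\int_0^1\mathsf n=\theta h$. Hence $Y'=Y\cap\{\mathsf n\ge\theta h/2\}$ has measure at least $\theta/4$. On $Y'$,
$$\mathbb E\,\Pi^\epsilon(x)^2\ge\sum_Ib_I(x)^2\gtrsim h.$$

Bonami's inequality [O, Chapter 9] states that $\mathbb E\Pi^4\le9^D(\mathbb E\Pi^2)^2$ for real polynomials of degree at most $D$ in independent signs. By Paley–Zygmund, $|\Pi^\epsilon(x)|\gtrsim\sqrt h$ with probability at least $9^{-D}/4$ for each $x\in Y'$. By Fubini, one choice of signs gives this bound on a subset of $Y'$ of measure $\gtrsim1$. Taking $R$ large in (7.6), we obtain
$$|\{x\in(0,1):|H^\epsilon(x)|>c\sqrt h\}|\ge2c,$$
with $c>0$ independent of $h$.

Finally, convolve the displaced measures and $g$ with a nonnegative, smooth, compactly supported approximate identity. There are only finitely many masses, and $g$ is a step function. The resulting values of $H$ therefore converge to $H^\epsilon(x)$ for all but finitely many $x$. Since $h$ is arbitrary, Theorem D follows. ∎

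### Necessity of (II) in rank one

Suppose $k=1$ and (II) fails. After permuting indices, the first $D$ exponents equal $1$. Write $\Gamma'=\mathbb R\gamma$, where all $\gamma_j\ne0$. Take $a_j=-\gamma_j/\gamma_n$, so that $a_0=-\gamma_d/\gamma_n\ne0$. The symbol of $H$ is $\hat K((\xi_j+a_j\xi_n)_{j\le D})$, a constant multiple of an element of $\mathfrak M$. Theorem D now gives the remaining assertion of Theorem C.

For Theorem A(c), take the functions of Theorem D. For a large constant $C$, the open set
$$E=\{x\in(0,1):|H(f_1,\dots,f_D,g)(x)|>\lambda,\ Mf_j(x)<C\text{ for all }j\le D\}$$
has measure at least $c/2$. Choose $f_d\in C_c^\infty(E)$ with $|f_d|\le1$ and $\int H(f_1,\dots,f_D,g)f_d\gtrsim\lambda$. Every interval meeting $E$ has $\langle f_j\rangle_Q<C$ for $j\le D$. Hence
$$M_{\vec s}(f_1,\dots,f_D,g,f_d)(x)\lesssim(1+|x|)^{-\sum1/s_j}.$$
The right side is integrable and independent of $\lambda$, so the sparse bound fails. ∎
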